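\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{Resume}{R\'esum\'e}
\newtheorem*{Abstr}{Abstract}
\newtheorem*{Conj}{Conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathbb V}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SC}{SC}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\res}{res}
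\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\newcommand{\tSC}{\widetilde{\SC}{}}

\begin{document}
\setcounter{tocdepth}{2}
\title{A case of the Beilinson--Bloch conjecture for special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14C25, 11F27, 11F70}
\maketitle

\begin{Resume}
Sur une vari\'et\'e de Shimura unitaire compacte de signature $(n,1)$ et de niveau quelconque, on montre que l'\'equivalence num\'erique et l'\'equivalence rationnelle co\"incident pour les cycles sp\'eciaux de codimension au plus $n/4$, ainsi que pour leurs produits par les puissances de la classe canonique. Une variante orthogonale s'applique aux espaces de modules de surfaces K3.
\end{Resume}

\begin{Abstr}
On a compact unitary Shimura variety of signature $(n,1)$ and arbitrary level, we show that numerical and rational equivalence coincide for special cycles of codimension at most $n/4$, and for their products with all powers of the canonical class. This proves the Beilinson--Bloch conjecture for these cycles. An orthogonal variant shows that the Noether--Lefschetz part of the Chow ring of every moduli space of polarized K3 surfaces injects into cohomology up to codimension $4$.
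\end{Abstr}

\tableofcontents

\section*{Introduction}

A Shimura variety of unitary or orthogonal type contains many Shimura subvarieties of the same type. The theta correspondence describes the cohomology classes of these special cycles (\cite{KM90}, \cite{Ku97}, \cite{BMM16}). Their classes in the Chow ring should be governed by the conjecture of Beilinson and Bloch (\cite{Be87}, \cite{Bl84}).

In codimension at least two, the main result about these Chow classes is the modularity of their generating series. It is proved in \cite{Bo99}, \cite{Zh09}, \cite{BR15} for orthogonal groups over $\Q$, and in \cite{Liu11}, \cite{Xia22}, \cite{Ra26} for unitary groups. Modularity gives many relations, but it does not assert that every cohomological relation lifts to the Chow ring. Kudla describes the ring of special cycles modulo the radical of the intersection pairing in \cite{Ku20}, and he assumes the Beilinson--Bloch conjecture in \cite{Ku21} to pass from cohomology to Chow groups. For particular lattices, lower bounds for the span of the special cycles follow from the injectivity of the Kudla--Millson lift (\cite{BF10}, \cite{KZ23}). On the square of a Shimura curve, a relation involving the canonical class and predicted by the conjecture is proved in \cite{Qiu24}.

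We consider a CM extension $E/F$ and a hermitian space $V$ over $E$ of dimension $m=n+1$. We assume that
\begin{enumerate}
\item[$\bullet$] $F\neq\Q$,
\item[$\bullet$] $V$ has signature $(n,1)$ at one real place and $(m,0)$ at the others.
\end{enumerate}
Let $\D$ be the ball of negative lines and $\Gamma\subset U(V)(F)$ a neat congruence subgroup. Then $S=\Gamma\backslash\D$ is a smooth projective variety of dimension $n$, defined over $\overline\Q$. Its canonical class is $m\lambda$, where $\lambda$ is the class of the tautological line bundle. For a totally positive subspace $U\subset V$, the lines orthogonal to $U$ define a \emph{special subvariety} $Z_U\subset S$ of codimension $\dim U$. We put
\[
\SC^r(S)=\sum_{\dim U\le r}\Q\cdot\lambda^{r-\dim U}[Z_U]\ \subset\ \CH^r(S)_\Q .
\]

\begin{Conj}[\textbf{Beilinson--Bloch}]
On a smooth projective variety over $\overline\Q$, a cycle whose cohomology class and Abel--Jacobi invariant are torsion is torsion in the Chow group.
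\end{Conj}

Let $\mathcal C_k(S)\subset\CH_k(S)_\Q$ be the span of the classes $\lambda^{\dim Z-k}[Z]$, where $Z$ runs over the special subvarieties such that
\[
\dim Z\ge k\qquad\text{and}\qquad \dim Z\ge\min(3n/4,\ 3k+3).
\]
The following theorem proves the conjecture on these spaces, in the stronger form where no Abel--Jacobi invariant is needed.

\begin{ThmA}
Let $1\le r\le n/4$.
\begin{enumerate}
\item[i)] The pairing $(z,z')\mapsto\deg(\lambda^{n-2r}zz')$ is non-degenerate on $\SC^r(S)$. In particular $\SC^r(S)$ injects into $H^{2r}(S,\Q)$.
\item[ii)] In the Chow ring, $\lambda^{n-2r+1}\SC^r(S)=\lambda^{n-2r+2}\SC^{r-1}(S)$.
\item[iii)] For every $k$, a numerically trivial element of $\mathcal C_k(S)$ is zero in $\CH_k(S)_\Q$.
\end{enumerate}
\end{ThmA}

\begin{Rem}
\begin{enumerate}
\item[$\bullet$] There is no condition on the level or on the ramification of $E/F$ and $V$.
\item[$\bullet$] Points i) and ii) say that the Lefschetz decomposition of these classes holds modulo rational equivalence. A class in $\SC^r(S)$ which is primitive in cohomology is killed by $\lambda^{n-2r+1}$ in the Chow ring.
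\item[$\bullet$] Some restriction on the codimension is necessary, as Heegner points show for $n=1$. We make no claim about special cycles outside the spaces $\mathcal C_k(S)$.
\end{enumerate}
\end{Rem}

The proof takes place in the tower of all levels. By modularity, $\SC^r/\lambda\SC^{r-1}$ is a quotient of a sum of full theta lifts $\Theta(\Pi)$, where $\Pi$ runs over holomorphic cuspidal representations of $U(r,r)$. In our range these lifts are irreducible. To detect the whole of $\Theta(\Pi)$ numerically, it is therefore enough to find one non-zero intersection number. As in \cite{Li92} and \cite{Ku20}, the doubling method provides one. This gives i).

Point ii) comes from a global sign. The generating series is built on an adelic hermitian space $\V$ whose local invariants have product $-1$. If ii) failed, a linear form on the Chow group would produce a holomorphic form $\Xi$ on $U(m-r,m-r)$ with a non-zero constant term $\Xi_P$ on the unitary axis. The spectral decomposition and the sign of $\V$ give respectively
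\begin{equation}\label{star}
M(0)\,\Xi_P=\Xi_P\qquad\text{and}\qquad M(0)\,\Xi_P=-\Xi_P,\tag{$\star$}
\end{equation}
where $M(s)$ is the global intertwining operator. This is a contradiction. The obstruction is of the same kind as the sign condition in Arthur's multiplicity formula, but the endoscopic classification is not used.

\begin{Rem}
Theorem A uses the modularity theorem of the recent preprint \cite{Ra26}. Over $\Q$, the orthogonal counterpart \cite{BR15} of that theorem leads to the following analogue of i), proved in the appendix.
\end{Rem}

\begin{ThmB}
Let $S$ be a connected Shimura variety of any congruence level, attached to a quadratic space over $\Q$ of signature $(n,2)$. If $4r<n$, then $\SC^r(S)$ injects into $H^{2r}(S,\Q)$.

In particular, on the moduli space $\mathcal F_{2d}$ of quasi-polarized K3 surfaces of any degree $2d$, every cohomological relation of codimension $r\le4$ between Noether--Lefschetz cycles and the Hodge class holds in the rational Chow ring.
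\end{ThmB}

\section{Geometric data}

\subsection{Special cycles after \cite{Ku97}}
We write $\A=\A_F$ and $H=U(V)$. For a neat compact open subgroup $K\subset H(\A_f)$, let
\[
X_K=H(F)\backslash\D\times H(\A_f)/K,\qquad \CH^r(X)=\varinjlim_K\CH^r(X_K)_\C .
\]
The transition maps are pull-backs. The space $\CH^r(X)$ is a smooth representation of $H(\A_f)$ whose $K$-invariants are $\CH^r(X_K)_\C$. For $y\in\CH^n(X_K)_\C$ we put $\deg y=\mathrm{vol}(K)\deg_{X_K}y$. This is an invariant linear form on $\CH^n(X)$, and $\deg\lambda^n>0$.

Let $x\in V^r$ span a totally positive subspace, and let $H_x$ be its stabilizer. For $h\in H(\A_f)$, the cycle $Z(x,h)_K$ is the push-forward under $[z,g]\mapsto[z,gh]$ of the Shimura variety of $H_x$ of level $H_x(\A_f)\cap hKh^{-1}$. Let $T$ be the Gram matrix of $x$, and let $\varphi\in S(V_f^r)$ be a $K$-invariant Schwartz function, where $V_f=V\otimes\A_f$. We set
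\[
Z(T,\varphi)=(-\lambda)^{r-\rk T}\sum_{h\in H_x(\A_f)\backslash H(\A_f)/K}\varphi(h^{-1}x)\,Z(x,h)_K .
\]
If $T$ does not arise in this way, we set $Z(T,\varphi)=0$. The map $\varphi\mapsto Z(T,\varphi)\in\CH^r(X)$ does not depend on $K$ and is $H(\A_f)$-equivariant (\cite[\S5]{Ku97}, \cite[\S3]{Liu11}).

\begin{notation}
We denote by $\SC^r\subset\CH^r(X)$ the span of the $Z(T,\varphi)$. We put $(\res_j\varphi)(x)=\varphi(0,x)$ for $x\in V_f^{r-j}$.
\end{notation}

The definition gives
\begin{equation}\label{sing}
Z(\diag(0_j,T),\varphi)=(-\lambda)^jZ(T,\res_j\varphi).
\end{equation}
Replacing $x$ by $xA$, with $A\in GL_r(E)$, only changes $\varphi$. Hence the $Z(T,\varphi)$ with $\det T=0$ span exactly $\lambda\SC^{r-1}$.

\subsection{Generating series}
Let $\V$ be the hermitian module over $\A_E$ with finite part $V_f$ which is positive definite at all real places. The product of its local invariants is $-1$. Thus $\V$ does not come from a hermitian space over $E$, and one calls it \emph{incoherent}.

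Let $G_r=U(r,r)$. We fix the standard additive character of $\A/F$. We also fix a unitary Hecke character $\chi$ of $E$ whose restriction to $\A^\times$ is the $m$-th power of the quadratic character of $E/F$. These define the Weil representation $\omega$ of $G_r(\A)$ on $S(\V^r)$, which commutes with the linear action of $H(\A_f)$.

We identify $\varphi\in S(V_f^r)$ with its product with the Gaussian at infinity, and we let $\bS_r$ be the span of the $G_r(\A)$-translates of these functions. Their archimedean components depend only on the Gram matrix. So $Z(T,\varphi_f\otimes\varphi_\infty)=\varphi_\infty(T)Z(T,\varphi_f)$ extends $Z(T,\cdot)$ to $\bS_r$, and we put
\[
Z(\varphi)=\sum_TZ(T,\varphi).
\]
Let $\mathcal M_r$ be the space of holomorphic automorphic forms on $G_r$ of weight $m$, that is, of the same type under the maximal compact subgroup at infinity as the Gaussian. Its subspace $\mathcal S_r$ of cusp forms is a direct sum, with finite multiplicities, of irreducible unitary representations of $G_r(\A_f)$.

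\begin{thm}[{\cite[Theorem 3.5]{Liu11}, \cite{Ra26}}]\label{modularity}
Let $r\le n$, let $\varphi\in S(V_f^r)$, and let $\ell$ be a linear form on $\CH^r(X)$. The series $g\mapsto\ell(Z(\omega(g)\varphi))$ converges absolutely and belongs to $\mathcal M_r$.
\end{thm}

Forms of a given level make up a finite-dimensional space. So $g\mapsto Z(\omega(g)\varphi)$ takes its values in a finite-dimensional subspace of $\SC^r$.

Let $P_j\subset G_r$ be the standard parabolic subgroup with Levi factor $GL_j(E)\times G_{r-j}$. A positive semi-definite matrix whose upper left block vanishes has the form $\diag(0_j,T)$. By \eqref{sing}, the constant term of $g\mapsto Z(\omega(g)\varphi)$ along $P_j$ is therefore
\begin{equation}\label{constant}
g\longmapsto(-\lambda)^j\,Z(\res_j\omega(g)\varphi).
\end{equation}
It transforms on the left under $GL_j(\A_E)$ by $\chi(\det)|\det|^{m/2}$.

\begin{thm}[\cite{KM90}, \cite{Ku97}, \cite{BMM16}]\label{product}
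The classes $Z(\varphi)\cdot Z(\varphi')$ and $Z(\varphi\otimes\varphi')$ are equal in cohomology.
\end{thm}

\subsection{Connected components}
Let $U(1)$ be the norm one torus of $E/F$. By strong approximation, the determinant identifies $\pi_0(X_K)$ with $U(1)(F)\backslash U(1)(\A_f)/\det K$. We regard a smooth character $\eta$ of $U(1)(F)\backslash U(1)(\A_f)$ as an element of $\CH^0(X)$, and we put
\[
\tSC^r=\sum_\eta\eta\cdot\SC^r .
\]
Let $S_K=(H(F)\cap K)\backslash\D$ be the neutral component of $X_K$.

\begin{lemma}\label{components}
Let $r<n$. The restriction to $S_K$ of a $K$-invariant element of $\tSC^r$ lies in $\SC^r(S_K)_\C$. Conversely, the extension by zero of an element of $\SC^r(S_K)$ lies in $\tSC^r$.
\end{lemma}

\begin{proof}
For $K'\subset K$, each component of a cycle $Z(x,h)_{K'}$ which lies above $S_K$ maps onto a special subvariety. This proves the first assertion.

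For the second it suffices to treat $[Z_U]$ with $\dim U=r$. Let $x$ be a basis of $U$, with Gram matrix $T$. Put $K_x=K\cap H_x(\A_f)$ and $K'=\{k\in K:\det k\in\det K_x\}$. The components of $Z(x,1)_{K'}$ and those of $X_{K'}$ are indexed by the same group, so exactly one component of $Z(x,1)_{K'}$ lies in $S_{K'}$.

By Witt's theorem, $K'x$ is compact and open in the set of tuples with Gram matrix $T$. Hence $Z(x,1)_{K'}=Z(T,\varphi)$ for some $\varphi$. We multiply this class by the characteristic function of $S_{K'}$, which is a combination of characters $\eta$, and we average over $K$. The result is a positive multiple of $[Z_U]$.
\end{proof}

\section{Theta lifts and Eisenstein series}

This section contains the three automorphic ingredients: the irreducibility of local theta lifts, the doubling integral, and the functional equation behind \eqref{star}.

\subsection{Local theta lifts in the stable range}
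Let $v$ be a finite place and $\varpi$ a uniformizer of $F_v$. Let $W$ be the split skew-hermitian space over $E_v$ of even dimension $w>0$, and let $G=U(W)$. For an irreducible unitary smooth representation $\pi$ of $G$, the full theta lift is the representation $\Theta(\pi)=(\omega_v\otimes\pi^\vee)_G$ of $H(F_v)$. Jacquet modules and induced representations are not normalized unless we say so. We omit unitary characters from the formulas.

The irreducibility of $\Theta(\pi)$ in the stable range is the subject of \cite{LM15} in the real case and of \cite{CZ23} in the $p$-adic case. We include a proof of the version that we need. It uses the notion of rank of Howe and Li (\cite{Li89}).

We shall twice use the following consequence of Casselman's asymptotic formula and of the boundedness of matrix coefficients. Let $Q$ be a parabolic subgroup of $G$, and let $d$ be an element of the centre of its Levi factor which contracts the unipotent radical $N_Q$. Then
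\begin{equation}\label{bounded}
\text{the eigenvalues of $d$ on $(\pi^\vee)_{N_Q}$ have absolute value at most $1$.}
\end{equation}

Suppose first that $E_v$ is a field and that $m\ge3$, and write $|\cdot|=|\cdot|_{E_v}$. Let $e,e'$ be a hyperbolic pair in $V_v$, with orthogonal complement $V_0$. Let $N_e$ be the unipotent radical of the stabilizer of the line $E_ve$. Let $t\in H(F_v)$ act by $\varpi$ on $e$, by $\varpi^{-1}$ on $e'$ and trivially on $V_0$. We call $c\in\mathbb R$ an \emph{exponent} of a representation $\sigma$ if $t$ has an eigenvalue of absolute value $|\varpi|^c$ on a subquotient of $\sigma_{N_e}$.

\begin{lemma}\label{exponents}
Every exponent of $\Theta(\pi)$ is equal to $w/2$ or is at least $(m-w)/2$.
\end{lemma}

\begin{proof}
We use Kudla's filtration \cite[Theorem 2.8]{Ku86}. In the mixed model, $\omega_v$ is the space of Schwartz functions on $W$ with values in the Weil representation $\omega_0$ of $(W,V_0)$, and
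\[
(g\varphi)(y)=\omega_0(g)\varphi(g^{-1}y),\qquad(t\varphi)(y)=|\varpi|^{w/2}\varphi(\varpi y).
\]
The module $(\omega_v)_{N_e}$ is supported on the isotropic vectors. On its quotient given by evaluation at $0$, the element $t$ acts by $|\varpi|^{w/2}$. Let $\mathcal J$ be the kernel of this evaluation.

Fix an isotropic vector $y\ne0$. Let $Q$ be the stabilizer of its line and $Q^1$ the stabilizer of $y$. Let $d$ be the element of the $GL_1$ factor of $Q$ which multiplies $y$ by $\varpi$. Then $\mathcal J$ is compactly induced from the representation of $Q^1$ on the coinvariants $\omega_{00}$ of $\omega_0$ under $y\otimes V_0$. On $\omega_{00}$, the group $N_Q$ acts trivially and $d$ acts by $|\varpi|^{(m-2)/2}$. In the induced model we therefore have
\[
(t\varphi)(g)=|\varpi|^{(w+m-2)/2}\varphi(d^{-1}g).
\]
Integration over $Q^1\backslash G$ identifies $(\mathcal J\otimes\pi^\vee)_G$ with a quotient of $\omega_{00}\otimes(\pi^\vee)_{N_Q}$. Left translation by $d$ multiplies the measure on $Q^1\backslash G$ by $|\varpi|^{1-w}$. Hence $t$ acts on this quotient by $|\varpi|^{(m-w)/2}(1\otimes d)$, and \eqref{bounded} concludes the proof.
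\end{proof}

\begin{proposition}\label{irreducible}
If $m>2w$, then at every finite place $\Theta(\pi)$ is irreducible or zero.
\end{proposition}

\begin{proof}
\textbf{Case 1:} $E_v$ is a field. The Witt index of $V_v$ is at least $w$. For a totally isotropic subspace $Y$, let $N_Y$ be the unipotent radical of its stabilizer and $C_Y$ the centre of $N_Y$. The characters of $C_Y$ correspond to the hermitian forms $\beta$ on $Y$. We write $\sigma\mapsto\sigma_\beta$ for the corresponding twisted Jacquet functors, which are exact.

Let $\sigma$ be an irreducible subquotient of $\Theta(\pi)$. Let $w'\le w$ be maximal such that $\sigma_{\beta'}\ne0$ for a non-degenerate form $\beta'$ on some $Y'$ of dimension $w'$. We claim that $w'=w$.

Suppose that $w'<w$. Write $V_v=Y'\oplus V'\oplus Y'^*$, choose $e,e'$ in $V'$, and put $Y=Y'\oplus E_ve$. By the Stone--von Neumann theorem,
\[
\sigma_{\beta'}=\omega'\otimes\sigma',
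\]
where $\omega'$ is the Weil representation of $U(V')\ltimes N_{Y'}$ and $\sigma'\ne0$ is a representation of $U(V')$. We have $C_Y=C_{Y'}\times(e\otimes Y')\times C_{E_ve}$. On the coinvariants $\omega''$ of $\omega'$ under $e\otimes Y'$, the group $C_{E_ve}$ acts trivially and $t$ acts by $|\varpi|^{w'/2}$. Thus
\[
\sigma_{\beta'\oplus\langle a\rangle}=\omega''\otimes\sigma'_{\langle a\rangle}\qquad(a\in F_v).
\]
By maximality this vanishes for $a\ne0$, so $C_{E_ve}$ acts trivially on $\sigma'$. The conjugates of this group generate a subgroup which contains $t$. Hence $t$ acts on $\sigma_{\beta'\oplus0}=\omega''\otimes\sigma'\ne0$ by a scalar of absolute value $|\varpi|^{w'/2}$.

The group $N_e$ stabilizes $Y$ and acts trivially on $Y/E_ve$, so it acts on $\sigma_{\beta'\oplus0}$. This action is trivial, because $t$ contracts $N_e$ and acts by a scalar. Therefore $w'/2$ is an exponent of $\Theta(\pi)$. This contradicts Lemma \ref{exponents} and proves the claim.

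Now let $\dim Y=w$. In the mixed model $\omega_v=S(W^w)\otimes\omega_1$ attached to $Y$, the group $C_Y$ acts through the Gram matrix on $W^w$. So the non-degenerate $\beta$ with $(\omega_v)_\beta\ne0$ form a single orbit under $GL(Y)$. For such a $\beta$, the tuples with this Gram matrix form a $G$-torsor. It follows that $\Theta(\pi)_\beta\simeq\pi^\vee\otimes\omega_1$, which is irreducible under $U(\beta)\ltimes N_Y$. By the claim, the exact functor $\sigma\mapsto\sigma_\beta$ kills no irreducible subquotient of $\Theta(\pi)$. Hence $\Theta(\pi)$ is irreducible.

\textbf{Case 2:} $v$ is split. Here $G=GL_w(F_v)$ acts on $S(M_{w\times m}(F_v))$ by $|\det g|^{-m/2}\varphi(g^{-1}x)$. We filter this space by the rank. The stratum of rank $j<w$ gives a representation induced from the stabilizer $Q$ of a subspace of dimension $j$. The element $d=\diag(1_j,\varpi^{-1}1_{w-j})$ acts on the inducing module by $|\varpi|^{m(w-j)/2}$. A non-zero map from this stratum to $\pi$ would give $d$ the eigenvalue $|\varpi|^{-(w-j)(m/2-j)}$ on $(\pi^\vee)_{N_Q}$, against \eqref{bounded}.

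So $\Theta(\pi)$ is a quotient of the contribution of the open stratum. That contribution is the normalized induction of an irreducible unitary representation of $GL_w\times GL_{m-w}$, and it is irreducible by \cite{Ber84}.
\end{proof}

By Howe duality (\cite{GT16}, \cite{Mi08}), a non-zero $\Theta(\pi)$ determines $\pi$.

\subsection{The doubling integral}
In this subsection $m>4r$. For $\varphi,\varphi'\in\bS_r$ we put $(\varphi,\varphi')=\int_{\V^r}\varphi\varphi'$. If $g^\dagger$ denotes the conjugate of $g$ by $\diag(1_r,-1_r)$, then
\[
(\omega(g)\varphi,\omega(g^\dagger)\varphi')=\chi(\det g)(\varphi,\varphi').
\]
Since $m>4r$, the matrix coefficient $\mu(g)=(\varphi,\omega(g)\varphi')$ is integrable on $G_r(\A)$ (\cite[\S2]{Li92}). For $f\in\mathcal S_r$ we set
\[
I(\varphi,\varphi',f)=\int_{G_r(\A)}(\varphi,\omega(g)\varphi')\,\overline{f(g)}\,dg .
\]
The next lemma is Li's non-vanishing argument from \cite{Li92}.

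\begin{lemma}\label{nonzero}
The function $g\mapsto I(\omega(g)\varphi,\varphi',f)$ is cuspidal. For every irreducible subspace $\Pi\subset\mathcal S_r$, it is non-zero for some $\varphi,\varphi'\in S(V_f^r)$ and some $f\in\Pi$.
\end{lemma}

\begin{proof}
The function is equal to $\chi(\det g)\,\overline{(R(\overline\mu)f)(g^\dagger)}$, where $R$ denotes right convolution. So it is cuspidal.

Take $f\ne0$ in $\Pi$. We choose $\varphi$ and $\varphi'$ so that $R(\overline\mu)f$ is a non-zero multiple of $f$. At infinity, $f$ and the Gaussian are lowest weight vectors of the same discrete series, so $\overline\mu_\infty$ acts on $f$ by a positive scalar. Outside a finite set of places we take the unramified vectors. As $\mu$ is integrable, the product of the resulting scalars is non-zero if this set is large enough.

At the remaining places we use the model $S(W^w)\otimes\omega_1$, with $w=2r$, which also exists at split places. Let $y$ be a basis of $W$, let $\xi\ne0$ be a vector of $\omega_1$, and let $J$ be a small compact open subgroup of $GL(W)$. The diagonal matrix coefficient of $1_{Jy}\otimes\xi$ is a positive multiple of the characteristic function of $J\cap G$. It acts on $f$ by a positive scalar.
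\end{proof}

For $q\ge1$ and $\varphi\in S(V_f^q)$, let
\[
\Phi_\varphi(g,s)=(\omega(g)\varphi)(0)\,|a(g)|^s,\qquad
\Eis(g,s,\varphi)=\sum_{\gamma\in P_q(F)\backslash G_q(F)}\Phi_\varphi(\gamma g,s).
\]
Here $a(g)$ is the determinant of the Levi component of $g$ in the Iwasawa decomposition. The series converges for $\Re s>q-m/2$ and has a meromorphic continuation. We use three standard facts.

\begin{thm}\label{eis}
\begin{enumerate}
\item[a)] \textup{(\cite{Sh97})} If $m>2q$, then $\Eis(\varphi)=\sum_\gamma(\omega(\gamma)\varphi)(0)$ converges for $\varphi\in\bS_q$. For $\varphi\in S(V_f^q)$, the function $g\mapsto\Eis(\omega(g)\varphi)$ lies in $\mathcal M_q$, and its constant term along $P_1$ is $\Eis(\res_1\omega(g)\varphi)$.
\item[b)] \textup{(\cite{KR94}; for unitary groups see \cite[\S12]{LZ22})} If $q=m$, then $\Eis(g,s,\varphi)$ is holomorphic at $s=0$. It vanishes there, because $\V$ is incoherent.
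\item[c)] \textup{(\cite{GPSR87}, \cite[\S22]{Sh97})} Let $b\ge r$ and let $\iota:G_b\times G_r\to G_{b+r}$ be the block diagonal embedding. For $\varphi\in S(V_f^b)$, $\varphi'\in S(V_f^r)$ and $f\in\mathcal S_r$, we have in the range of convergence
\[
\int_{G_r(F)\backslash G_r(\A)}\Eis(\iota(g,g'),s,\varphi\otimes\varphi')\overline{f(g')}\,dg'
=\sum_{\gamma\in P_{b-r}(F)\backslash G_b(F)}\Psi(\gamma g,s),
\]
\[
\Psi(g,s)=\int_{G_r(\A)}\Phi_{\varphi\otimes\varphi'}(\delta\iota(g,g'),s)\overline{f(g')}\,dg' .
\]
Here $P_0=G_b$, and $\delta$ represents the open double coset. The function $\Psi(\cdot,s)$ is invariant under the unipotent radical of $P_{b-r}$, is cuspidal on $G_r$, and transforms under $GL_{b-r}(\A_E)$ by $\chi(\det)|\det|^{s+m/2}$.
\end{enumerate}
\end{thm}

One can take $\delta$ in $G_{2r}(F)$, so that $(\omega(\delta)\phi)(0)$ is a non-zero constant times $\int_{\V^r}\phi(0,x,x)\,dx$. The integral defining $\Psi$ is then a doubling integral for $G_r$. It converges absolutely for $\Re s>2r-m/2$, hence near $s=0$, and
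\begin{equation}\label{section}
\Psi(g,0)=c\cdot I(\res_{b-r}\omega(g)\varphi,\varphi',f),\qquad c\neq0 .
\end{equation}

\subsection{A functional equation for constant terms}
Let $P=P_j\subset G_b$, with Levi factor $L$ and unipotent radical $N$. Let $A_L\simeq\mathbb R_{>0}$ be the split part of the centre of $L$ at infinity. Let $\tau(g)$ be $\log|\det|$ of the $GL_j$-component of $g$ in the Iwasawa decomposition. We denote by $\mathcal A^2_P$ the space of automorphic forms $\Psi$ on $N(\A)L(F)\backslash G_b(\A)$ such that each function $l\mapsto\delta_P^{-1/2}(l)\Psi(lg)$ is $A_L$-invariant and square-integrable modulo $A_L$.

For $\Psi\in\mathcal A_P^2$, let $\mathcal E(\Psi,s)$ be the Eisenstein series of $\Psi e^{s\tau}$. The intertwining operator sends $\Psi e^{s\tau}$ to $(M(s)\Psi)e^{-s\tau}$. Both $\mathcal E(\Psi,s)$ and $M(s)$ are holomorphic on the imaginary axis, and $M(-s)M(s)=1$ (\cite{MW95}).

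We call an automorphic form \emph{tempered} if its normalized exponents along every maximal parabolic subgroup have real part $\le0$.

\begin{thm}[{\cite[Theorems 13--15]{Fr98}}]\label{franke}
Consider the tempered automorphic forms on a connected reductive group which are invariant under the split part of the centre at infinity. They form a direct sum indexed by the conjugacy classes of Levi subgroups $L'$. The summand of $L'$ is spanned by the derivatives of all orders, at purely imaginary parameters, of the Eisenstein series attached to square-integrable forms on $L'$.
\end{thm}

We also need the constant term along $P$ of such an Eisenstein series $\mathcal E(\Psi',\nu)$, with $\nu$ imaginary (\cite[\S6]{BL24}). Its part with unitary $A_L$-exponents is
\begin{equation}\label{weak}
\sum_{u\,:\,uL'u^{-1}\subset L}\mathcal E^P(M(u,\nu)\Psi',u\nu),
\end{equation}
where $u$ runs over the usual Weyl group representatives and $\mathcal E^P$ is an Eisenstein series on $L$. The other terms involve proper constant terms of $\Psi'$, and their exponents have negative real part.

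\begin{proposition}\label{functional}
\begin{enumerate}
\item[a)] If $\Xi$ is tempered and $\Xi_P\in\mathcal A_P^2$, then $M(0)\Xi_P=\Xi_P$.
\item[b)] If $\Psi\in\mathcal A_P^2$ and $\mathcal E(\Psi,0)=0$, then $M(0)\Psi=-\Psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Point b) is \eqref{weak} for $L'=L$.

For a), let $\Xi$ be any tempered form. The part of $\Xi_P$ with normalized exponent $0$ is a polynomial in $\tau$ whose coefficients are tempered on $L$. Using Theorem \ref{franke} for $L$, we project these coefficients to the square-integrable summand. This defines $c(\Xi)\in\mathcal A_P^2\otimes\C[\tau]$.

We now decompose $\Xi$ by Theorem \ref{franke} for $G_b$ and apply \eqref{weak}. Only the class of $L$ contributes to $c(\Xi)$, and only through derivatives at $s=0$.

Identify $\mathcal A_P^2\otimes\C[\tau]$ with the principal parts at $0$ of $\mathcal A_P^2$-valued Laurent series, through $p\mapsto\Res_{s=0}p(s)e^{s\tau}$. Put $(\mathbf Mp)(s)=-M(-s)p(-s)$. Then \eqref{weak} reads
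\[
c\big(\Res_{s=0}\mathcal E(p(s),s)\big)=p+\mathbf Mp .
\]
The relation $M(-s)M(s)=1$ gives $\mathbf M^2=1$. Hence $\mathbf Mc(\Xi)=c(\Xi)$ for every tempered $\Xi$. Under the hypothesis of a), $c(\Xi)$ is the principal part $\Xi_P/s$, whose image under $\mathbf M$ is $M(0)\Xi_P/s$.
\end{proof}

\section{A case of the Beilinson--Bloch conjecture}

\subsection{Intersection numbers}
From now on $n\ge4$. The next lemma is a form of the Siegel--Weil formula. We give a proof which also applies in the non-compact situation of the appendix.

\begin{lemma}\label{SW}
If $m>2q$, then for every $\eta$ and every $\varphi\in\bS_q$,
\[
\deg\big(\eta\,\lambda^{n-q}Z(\varphi)\big)=(-1)^q\deg(\eta\,\lambda^n)\,\Eis(\varphi).
\]
Moreover $\deg(\eta\lambda^n)=0$ if $\eta\ne1$.
\end{lemma}

\begin{proof}
The last assertion follows from the invariance of $\deg$. For the formula we use induction on $q$, the case $q=0$ being trivial. Let $D(\varphi)$ be the difference of the two sides, and let $\varphi\in S(V_f^q)$. By \eqref{constant}, Theorem \ref{eis} a) and the induction hypothesis, $g\mapsto D(\omega(g)\varphi)$ is a holomorphic form with zero constant term along $P_1$. It is therefore a cusp form.

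The group $H(\A_f)$ acts on $D$ by a character of finite order. If $D\ne0$, we get an irreducible $\Pi\subset\mathcal S_q$ such that, at a non-split place $v$, the lift $\Theta(\Pi_v)$ has such a character as a quotient. Then $0$ is an exponent of $\Theta(\Pi_v)$. Since $m>2q$, this contradicts Lemma \ref{exponents}.
\end{proof}

\begin{notation}
Let $4r\le n$. For $z,z'\in\CH^r(X)$ we put $B_r(z,z')=\deg(\lambda^{n-2r}zz')$. For $r\ge1$, $\varphi\in S(V_f^r)$ and $f\in\mathcal S_r$ we put
\[
\theta(\varphi,f)=\int_{G_r(F)\backslash G_r(\A)}Z(\omega(g)\varphi)\,\overline{f(g)}\,dg\ \in\ \SC^r .
\]
We denote by $\Cusp^r$ the span of these classes.
\end{notation}

We combine Theorem \ref{product}, Lemma \ref{SW} for $q=2r$, and Theorem \ref{eis} c) for $b=r$. With \eqref{section}, this gives a constant $c'\ne0$ such that
\begin{equation}\label{rallis}
B_r\big(Z(\varphi),\theta(\varphi',f)\big)=c'\,I(\varphi,\varphi',f)\qquad(\varphi\in\bS_r).
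\end{equation}
Theorem \ref{product} and Lemma \ref{SW} also give
\begin{equation}\label{twists}
B_r(\eta\SC^r,\eta'\SC^r)=0\qquad\text{if }\eta\eta'\ne1 .
\end{equation}

\subsection{Proof of the main theorem}
Let $1\le r\le n/4$. There are four steps.
\begin{enumerate}
\item[$\bullet$] We decompose $\SC^r$ into $\lambda\SC^{r-1}$ and $\Cusp^r$.
\item[$\bullet$] We show that $B_r$ is non-degenerate, using the irreducibility of theta lifts.
\item[$\bullet$] We show that $\lambda^{n-2r+1}\Cusp^r=0$, using the incoherence of $\V$.
\item[$\bullet$] We descend to $S$, and we deduce iii) by applying ii) to special subvarieties.
\end{enumerate}

\medskip
\textbf{Step 1: Decomposition of $\SC^r$.} We prove that
\begin{equation}\label{decomp}
\SC^r=\lambda\SC^{r-1}+\Cusp^r,\qquad B_r(\lambda\SC^{r-1},\Cusp^r)=0 .
\end{equation}
Let $\ell$ be a linear form which kills both summands. By \eqref{constant}, the form $\ell(Z(\omega(g)\varphi))$ is cuspidal. It is also orthogonal to $\mathcal S_r$, so it vanishes. Its Fourier coefficients then show that $\ell$ kills $\SC^r$. This proves the first equality.

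By \eqref{rallis} and Lemma \ref{nonzero}, the function $g\mapsto B_r(Z(\omega(g)\varphi),\theta(\varphi',f))$ is cuspidal. The vanishing of its singular Fourier coefficients is the second equality.

\medskip
\textbf{Step 2: Non-degeneracy of the intersection pairing.} Write $\mathcal S_r=\bigoplus_i\Pi_i$ with $\Pi_i$ irreducible. The map $\theta$ induces an $H(\A_f)$-equivariant surjection
\[
\mathcal U=\big(S(V_f^r)\otimes\overline{\mathcal S_r}\big)_{G_r(\A_f)}=\bigoplus_i\Theta(\Pi_i)\longrightarrow\Cusp^r,
\]
where $\Theta(\Pi)$ is the restricted tensor product of the $\Theta(\Pi_v)$. By \eqref{rallis} and Lemma \ref{nonzero}, for every irreducible subspace $\Pi\subset\mathcal S_r$ the image of $\Theta(\Pi)$ pairs non-trivially with $\SC^r$. In particular $\Theta(\Pi)\ne0$. It is irreducible by Proposition \ref{irreducible}, and it determines the isomorphism class of $\Pi$.

By Schur's lemma, every non-zero subrepresentation of $\mathcal U$ contains the summand $\Theta(\Pi)$ attached to some irreducible subspace $\Pi\subset\mathcal S_r$. So the inverse image in $\mathcal U$ of the radical of $B_r$ on $\SC^r$ is zero. Thus $\mathcal U\simeq\Cusp^r$, and $B_r$ is non-degenerate on $\Cusp^r$ by \eqref{decomp}.

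We have $B_r(\lambda y,\lambda y')=B_{r-1}(y,y')$, and $B_0$ is non-degenerate. By induction and \eqref{decomp}, $B_r$ is non-degenerate on $\SC^r$. By \eqref{twists}, it is also non-degenerate on $\tSC^r$.

\medskip
\textbf{Step 3: The sign obstruction.} Put $b=m-r=n-r+1$, so that $b-r=n-2r+1$. Let $\mathcal K$ be the kernel of $\lambda^{b-r}$ on $\Cusp^r$, and suppose that $\mathcal K\ne\Cusp^r$.

By Step 2, $\Cusp^r$ is a direct sum of irreducible admissible representations with finite multiplicities, and it carries a non-degenerate invariant pairing. The proper subrepresentation $\mathcal K$ is therefore orthogonal to some non-zero element
\[
z'=\sum_i\theta(\varphi_i,f_i)\in\Cusp^r .
\]

We claim that there is a linear form $\ell$ on $\CH^b(X)$ such that
\begin{equation}\label{ell}
\ell(\lambda^{b-r}z)=B_r(z,z')\qquad\text{for all }z\in\SC^r .
\end{equation}
Indeed, suppose that $\lambda^{b-r}z=0$, and write $z=\lambda y+z_0$ with $z_0\in\Cusp^r$. For $y'\in\SC^{r-1}$ we have
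\[
0=\deg(\lambda^{b-r}zy')=B_r(z,\lambda y')=B_{r-1}(y,y').
\]
So $y=0$ and $z\in\mathcal K$, whence $B_r(z,z')=0$. This proves the claim. By \eqref{decomp}, $\ell$ kills $\lambda^{b-r+1}\SC^{r-1}$.

Let $\varphi\in S(V_f^b)$. By Theorem \ref{modularity}, the function $\Xi(g)=\ell(Z(\omega(g)\varphi))$ is an automorphic form on $G_b$. Formula \eqref{constant} shows that its constant term along $P_j$ vanishes for $j>b-r$. For $j\le b-r$ we have $\delta_{P_j}^{1/2}=|\det|^{(2b-j)/2}$, so the normalized exponent is
\[
\frac m2-\frac{2b-j}2=\frac{j-(b-r)}2\le0 .
\]
Thus $\Xi$ is tempered. Let $P=P_{b-r}$. By \eqref{constant} and \eqref{ell},
\begin{equation}\label{XiP}
\Xi_P(g)=(-1)^{b-r}B_r\big(Z(\res_{b-r}\omega(g)\varphi),z'\big).
\end{equation}

Let $\Psi(g,s)$ be the sum over $i$ of the sections which Theorem \ref{eis} c) attaches to $(\varphi,\varphi_i,f_i)$. As $\delta_P^{1/2}=|\det|^{m/2}$, the functions $\Psi(\cdot,s)e^{-s\tau}$ form a holomorphic family in $\mathcal A_P^2$ for $\Re s>2r-m/2$. By \eqref{section}, \eqref{rallis} and \eqref{XiP}, $\Xi_P$ is a non-zero constant times $\Psi(\cdot,0)$. In particular $\Xi_P\in\mathcal A_P^2$, and Proposition \ref{functional} a) gives
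\[
M(0)\Xi_P=\Xi_P .
\]

On the other hand, by Theorem \ref{eis} c) and meromorphic continuation, $\mathcal E(\Psi(\cdot,0),0)$ is the function
\[
g\longmapsto\sum_i\int_{G_r(F)\backslash G_r(\A)}\Eis(\iota(g,g'),0,\varphi\otimes\varphi_i)\,\overline{f_i(g')}\,dg' .
\]
Since $b+r=m$, it vanishes by Theorem \ref{eis} b). Proposition \ref{functional} b) then gives
\[
M(0)\Xi_P=-\Xi_P .
\]

This is \eqref{star}, so $\Xi_P=0$ for every $\varphi$. We restrict \eqref{XiP} to $G_r(\A)$ and take Fourier coefficients. We find that $z'$ is orthogonal to $\SC^r$, which contradicts Step 2. Hence $\lambda^{n-2r+1}\Cusp^r=0$, and \eqref{decomp} gives
\begin{equation}\label{lefschetz}
\lambda^{n-2r+1}\,\tSC^r=\lambda^{n-2r+2}\,\tSC^{r-1}.
\end{equation}

\medskip
\textbf{Step 4: End of the proof.} For $S=S_K$, points i) and ii) follow from Step 2 and \eqref{lefschetz}, by averaging over $K$ and applying Lemma \ref{components}. Both assertions are insensitive to the extension of coefficients from $\Q$ to $\C$. In general there is a finite covering $S_K\to S$. Pull-back and push-forward along it preserve special cycles and commute with $\lambda$, so i) and ii) descend to $S$.

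We prove iii). Let now $r=\lfloor n/4\rfloor$. If $k\ge n-r$, then $\mathcal C_k(S)=\SC^{n-k}(S)$ and i) applies, the case $k=n$ being trivial. Suppose that $k<n-r$. We first show that
\begin{equation}\label{reduce}
\mathcal C_k(S)=\lambda^{n-k-r}\SC^r(S).
\end{equation}
The right-hand side is spanned by the generators with $\dim Z\ge3n/4$. Consider a generator given by $Z_U$ of dimension $j$, with $3k+3\le j<3n/4$. Then $n'=j+k+1$ satisfies $4(k+1)\le n'<n$.

Choose $U'\subset U$ of dimension $n-n'$. The orthogonal complement of $U'$ defines a ball quotient $S'$ of dimension $n'$, of the same type as $S$, with a finite map to $S$. The subvariety $Z_U$ is the image of a special subvariety of $S'$ of codimension $k+1$. Point ii) for $S'$ reads
\[
\lambda^{j-k}\SC^{k+1}(S')=\lambda^{j-k+1}\SC^k(S').
\]
Pushing forward, we write $\lambda^{j-k}[Z_U]$ as a combination of generators with $\dim Z>j$. Descending induction on $j$ proves \eqref{reduce}.

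Put $r'=\min(r,k)$. If $k<r$, we apply ii) in codimensions $r,r-1,\dots,k+1$. In all cases we obtain $\mathcal C_k(S)=\lambda^{n-k-r'}\SC^{r'}(S)$. Suppose that $\lambda^{n-k-r'}y$ is numerically trivial, with $y\in\SC^{r'}(S)$. Intersecting it with $\lambda^{k-r'}\SC^{r'}(S)$ shows that $y$ lies in the radical of the pairing of i). Hence $y=0$. \qed

\section{Appendix}

In this appendix we prove Theorem B. Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, and put $m=n+2$. The hypothesis $4r<n$ becomes $m\ge4r+3$. Special subvarieties and $\SC^r(S)$ are defined as in the introduction, from the positive definite subspaces of $V$.

\begin{proof}[Proof of Theorem B]
We take $H=SO(V)$, we let $\D$ be the space of oriented negative planes, and we let $G_r(\A)$ be the metaplectic cover of $Sp_{2r}(\A)$. The space $\V$ again has finite part $V_f$ and is positive definite at infinity, and $\mathcal M_r$ consists of Siegel forms of weight $m/2$. We check the ingredients of Steps 1 and 2.

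\emph{Generating series.} Theorem \ref{modularity} is the main theorem of \cite{BR15}, and Theorem \ref{product} holds in the Chow ring by \cite{YZZ09}; see also \cite[Theorems A and C]{HM22}. These results are stated for $GSpin(V)$ and arbitrary lattices. They pass to $SO(V)$ because pull-back along a finite covering is injective on rational Chow groups. Lemma \ref{components} holds with the spinor norm in place of the determinant.

\emph{Degrees.} The class $\lambda$ extends to an ample class on the Baily--Borel compactification $\overline X_K$, whose boundary has dimension at most $1$. For $q\le n-2$ we therefore have
\[
\CH^q(X_K)=\CH_{n-q}(\overline X_K),\qquad H^{2q}(X_K,\Q)=H_{2n-2q}(\overline X_K,\Q).
\]
So $\deg(\lambda^{n-q}y)$ is defined for $y\in\CH^q(X)$, is invariant under $H(\A_f)$, and depends only on the cohomology class of $y$. We only need $q\le2r\le n-2$.

\emph{Exponents.} Now $W$ is symplectic and $|\cdot|$ is the absolute value of $\Q_p$. In the proof of Lemma \ref{exponents}, translation by $d$ multiplies the measure by $|\varpi|^{-w}$ instead of $|\varpi|^{1-w}$. So every exponent of $\Theta(\pi)$ is equal to $w/2$ or is at least $(m-w-2)/2$. This bound is at least $w/2$ for $w=2r$, and it is positive for $w\le4r$.

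\emph{Irreducibility.} Let $w=2r$. The Witt index of $V_p$ is at least $w$, since $m\ge2w+3$. We follow Case 1 of Proposition \ref{irreducible}, with $C_Y=\wedge^2Y$. The forms $\beta$ are now alternating, so $w'$ is even.

If $w'<w$, we take $Y=Y'\oplus Y''$, where $Y''\subset V'$ is an isotropic plane containing $e$. By maximality of $w'$, the group $C_{Y''}$ acts trivially on $\sigma'$. Since $\dim V'\ge7$, its conjugates generate the kernel of the spinor norm in $SO(V')$, which contains $t^2$. So $t^2$ acts on $\sigma_{\beta'\oplus0}$ by a scalar of absolute value $|\varpi|^{w'}$. As before, $N_e$ acts trivially on this space and $w'/2$ is an exponent, which is impossible. The end of the proof is unchanged. It shows that $\Theta(\pi)$ is irreducible under $SO(V_p)$, and that $\pi$ is recovered from $\Theta(\pi)_\beta\simeq\pi^\vee\otimes\omega_1$.

\emph{Convergence.} Since $m>4r+2$, the Siegel Eisenstein series of weight $m/2$ converge in genus $q\le2r$, and the matrix coefficients of $\omega$ are integrable on $G_r(\A)$ (\cite{Li92}). Thus Lemma \ref{nonzero}, Theorem \ref{eis} a), Theorem \ref{eis} c) for $b=r$, and Lemma \ref{SW} for $q\le2r$ all hold.

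Steps 1 and 2 now apply without change, and $B_r$ is non-degenerate on $\tSC^r$. Since $B_r$ factors through cohomology, $\tSC^r$ injects into cohomology. By Lemma \ref{components}, so does $\SC^r(S_K)$ for $K$ neat. A general $S$ is the quotient of some $S_K$ by a finite group, and the result follows by pull-back.

Finally, $\mathcal F_{2d}$ is such a variety with $n=19$, and its special subvarieties are the irreducible Noether--Lefschetz cycles. The condition $4r<19$ holds for $r\le4$.
\end{proof}

\begin{Rem}
By \cite{PY20}, the tautological ring of $\mathcal F_{2d}$ is generated by Noether--Lefschetz cycles. So it injects into cohomology up to codimension $4$. By \cite[Theorem 1.2]{BLMM17}, which relies on Arthur's classification, these cycles span $H^{2r}(\mathcal F_{2d},\Q)$ for $r\le4$. With Theorem B this gives $\SC^r(\mathcal F_{2d})\simeq H^{2r}(\mathcal F_{2d},\Q)$ in that range.
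\end{Rem}

\end{document}
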